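\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\CN}{\mathcal N}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\DD}{\mathbb D}
\newcommand{\pH}{{}^pH}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\uch}{\underline{\operatorname{ch}}}
\newcommand{\Coh}{\operatorname{Coh}}
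\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title[Multiplicities on spherical varieties over finite fields]{Multiplicities of irreducible representations on spherical varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the branching problem for a connected spherical subgroup $H$ of a reductive group $G$ over a finite field. For every irreducible representation of $G(\Fq)$, with no condition on $q$, we express its multiplicity through the action of Frobenius on the cells of $H$-orbits in the flag variety. For a classical group it follows that the multiplicities in a unipotent family form a sum of characteristic functions of affine Lagrangian subspaces, and that they are bounded by multiplicities of principal series representations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $G$ be a connected reductive group over $\Fq$ with Frobenius map $F$. Representations are taken over $\Ql$, where $\ell\nmid q$. Given a connected $F$-stable subgroup $H$ and a character $\nu$ of $H^F$, the branching problem asks for the numbers
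\[
m(\pi,\nu)=\dim\Hom_{H^F}(\pi,\nu),\qquad \pi\in\mathrm{Irr}(G^F).
\]
The natural setting is that of a \emph{spherical} subgroup, one with finitely many orbits on the flag variety. Symmetric subgroups are spherical, and so are the subgroups which define Whittaker, Shalika and Bessel models.

Liu and Wang \cite{LW} determined the first descents of the unipotent cuspidal representations of orthogonal and symplectic groups. Wang \cite{W} then solved the Gan-Gross-Prasad problem for these groups, for large odd $q$. Both papers rest on the theta correspondence, which is available only for special pairs. Other pairs have been treated one at a time: symmetric subgroups in type $A$ by Henderson \cite{He}, the pair $G(\Fq)\subset G(\mathbb F_{q^2})$ by Lusztig \cite{L4}, and Shalika subgroups by Shi and Wang \cite{SW}.

For a general spherical subgroup, three kinds of results are known. The multiplicities are bounded independently of $q$, by Aizenbud-Avni \cite{AA} and Shechter \cite{She}. The multiplicities of Deligne-Lusztig virtual characters were computed by Shi \cite{Shi}, following Lusztig \cite{L2} and Reeder \cite{R}. Those of the unipotent principal series were described by Ma, Qiu, Yun and Zou \cite{MQYZ}. These results do not give $m(\pi,\nu)$ in general, because Deligne-Lusztig characters do not span the class functions. The unipotent cuspidal representations of \cite{LW} are typical of what is missed.

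The aim of this paper is to prove a formula for $m(\pi,\nu)$ which holds for every $G$, every connected spherical $H$, every irreducible $\pi$ and every $q$.

\subsection{Spherical data}

Let $H\subset G$ be connected, $F$-stable and spherical. Let $\widehat H\to H$ be an \'etale isogeny of connected groups over $\Fq$ whose kernel $S$ is fixed pointwise by $F$. The rule $\partial(h)=\hat h^{-1}F(\hat h)$, where $\hat h$ lifts $h$, is a surjective homomorphism $H^F\to S$. We call $(H,\nu)$ a \emph{spherical datum} if $\nu=\chi\circ\partial$ for such an isogeny and a character $\chi$ of $S$.

Pulling back the Lang isogeny shows that this covers every character obtained from an $\Fq$-homomorphism of $H$ to a connected commutative group. In particular it covers $\nu=1$, and the Bessel data for $G=\SO(V)\times\SO(W)$ used in \cite{LW}.

\subsection{Cells and traces}\label{ss:cells}

Fix an $F$-stable Borel subgroup $B=TU$. Fix an integer $r$, prime to $q$, which is divisible by $|T^{wF}|$ for all $w$ in the Weyl group. Let $\widehat B\to B$ be the pull-back of the $r$-th power map of $T$, and put
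\[
\fB=G/\widehat B .
\]
This is a smooth proper stack, a gerbe over $G/B$. A sheaf on it is a sum of sheaves on $G/B$ twisted by characters of the $r$-torsion of $T$. The untwisted sheaves account for the unipotent representations.

The simple $G$-equivariant perverse sheaves on $\fB\times\fB$ fall into Lusztig's two-sided cells. Each two-sided cell $\cc$ spans a multifusion category $(\CC_\cc,\odot)$.

A spherical datum gives finitely many simple $\widehat H$-equivariant perverse sheaves on $\fB$ with central character $\chi$. They are indexed by orbits with local systems, as in \cite{LV,MS}. We show in Section \ref{sec3} that they are distributed among module categories $\CM_\cc$ over the $\CC_\cc$. The indecomposable summands of $\CM_\cc$ are called the \emph{cells of $(H,\nu)$ over $\cc$}. Pull-back by $F$ permutes them.

Let $\cc$ be $F$-stable. An \emph{$F$-trace} on $\CC_\cc$ is a contravariant linear functor $Z$ to finite-dimensional vector spaces, together with natural isomorphisms
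\[
c_{A,A'}:Z(A'\odot F^*A)\to Z(A\odot A'),\qquad
c_{A\odot A',A''}=c_{A,A'\odot A''}\circ c_{A',A''\odot F^*A}.
\]
The main example is the trace of Frobenius on $\CM_\cc$,
\begin{equation}\label{eq:V}
V_{H,\nu}(A)=\bigoplus_{m\in\mathrm{Irr}\,\CM_\cc}\Hom(A\odot F^*m,\,m).
\end{equation}

\subsection{Main result}

Lusztig's classification divides $\mathrm{Irr}(G^F)$ into families $\CE_\cc$, one for each $F$-stable $\cc$. In Section \ref{sec5} we attach to $\pi\in\CE_\cc$ an $F$-trace $Z_\pi$, defined by the intersection cohomology of Deligne-Lusztig varieties. It does not depend on $(H,\nu)$.

\begin{theorem}\label{main}
Let $\cc$ be an $F$-stable two-sided cell.

(i) The map $\pi\mapsto Z_\pi$ is a bijection from $\CE_\cc$ to the set of isomorphism classes of simple $F$-traces on $\CC_\cc$.

(ii) For every spherical datum $(H,\nu)$ there is an isomorphism of $F$-traces
\[
V_{H,\nu}\cong\bigoplus_{\pi\in\CE_\cc}Z_\pi\otimes\Hom_{H^F}(\pi,\nu).
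\]
Thus $m(\pi,\nu)$ is the multiplicity of $Z_\pi$ in $V_{H,\nu}$.
\end{theorem}

Part (i) is a form of Lusztig's description of a family as a categorical centre \cite{L5,L6}. We recover it from the case of the diagonal in $G\times G$. The new statement is (ii).

The formula can be made concrete in terms of Lusztig's finite group $\Gamma$ attached to $\cc$. Consider the following cases.
\begin{itemize}
\item[(a)] $G$ is split, $\cc$ is unipotent, and no component of $\cc$ is one of the three exceptional cells in types $E_7$, $E_8$.
\item[(b)] $\cc$ is unipotent, and each simple factor of $G$ is $F$-stable and of type $A$, $B$, $C$, $D$, ${}^2\!A$ or ${}^2\!D$.
\item[(c)] $G$ is $\mathrm{GL}_n$, $\mathrm U_n$ or $\SO_{2n+1}$, and $\cc$ is arbitrary.
\end{itemize}
In each of them Theorem \ref{main} (i) gives a labelling $\pi_{x,\sigma}$ of $\CE_\cc$ by conjugacy classes of pairs $x\in\Gamma$, $\sigma\in\mathrm{Irr}\,Z_\Gamma(x)$.

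\begin{theorem}\label{gamma}
In cases (a), (b) and (c), each spherical datum determines a finite $\Gamma$-set $\Xi$ and a permutation $f$ of $\Xi$ commuting with $\Gamma$. The $\Gamma$-orbits are the cells of $(H,\nu)$ over $\cc$, and $f$ permutes them as $F^*$ does. One has
\[
m(\pi_{x,\sigma},\nu)=\sum_{\xi\in Z_\Gamma(x)\backslash\Xi^{xf}}\dim\Hom_{Z_\Gamma(x)_\xi}(\sigma,\varepsilon_{x,\xi}),
\]
where $\varepsilon_{x,\xi}$ is a one-dimensional character of the stabilizer $Z_\Gamma(x)_\xi$, defined in Section \ref{sec6}.
\end{theorem}

This has the shape of Prasad's conjectural formula for Galois pairs over local fields \cite{P}. For $\mathrm{GL}_n$ and $\mathrm U_n$ the group $\Gamma$ is trivial, so $m(\pi,\nu)$ is the number of $F$-stable cells. For example, take a torus $H$ in $\mathrm{PGL}_2$. Its two fixed points on $\mathbb P^1$ are the cells belonging to the Steinberg representation, which therefore has multiplicity $2$ or $0$ according as $H$ is split or not.

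In cases (b) and (c) we have $\Gamma\cong(\mathbb Z/2)^d$, and the family is labelled by the symplectic $\mathbb F_2$-space $\Gamma\times\widehat\Gamma$. Write $\nu_n$ for the character of $H^{F^n}$ defined by the same isogeny and the same $\chi$.

\begin{corollary}\label{classical}
Assume (b) or (c), and let $N$ be the number of $F$-stable cells of $(H,\nu)$ over $\cc$.

(i) The function $\pi\mapsto m(\pi,\nu)$ on $\CE_\cc$ is a sum of $N$ characteristic functions of affine Lagrangian subspaces. In particular
\[
m(\pi,\nu)\le N,\qquad \sum_{\pi\in\CE_\cc}m(\pi,\nu)=2^dN .
\]

(ii) There are $n\ge1$ and an irreducible principal series representation $\pi'$ of $G^{F^n}$, unipotent if $\cc$ is, such that $m(\pi,\nu)\le m(\pi',\nu_n)$ for all $\pi\in\CE_\cc$.
\end{corollary}

So in case (c), multiplicity one for the principal series over all finite extensions implies multiplicity one for all irreducible representations. In case (b) the same holds within the unipotent representations. For the Bessel descent from $\SO_{2k(k+1)+1}$ to $\SO^\pm_{2k^2}$ one has $d=2k-1$, and the cuspidal pair found in \cite{LW} is one point of an affine Lagrangian subspace of $2^{2k-1}$ pairs with Bessel models.

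We point out two limits of these results. Fourier-Jacobi models are not covered, since the Weil representation is not a character. Also, when $\Gamma\neq1$ the data in Theorem \ref{gamma} depend on the associativity constraint of $\CM_\cc$, and we do not tabulate them for individual pairs.

Our proof constructs all invariant functionals as Lefschetz-Verdier traces. The truncation by cells is Lusztig's \cite{L3,L5}. The passage from cells of a module to module categories has an algebraic counterpart in \cite{MMMTZ}, and our use of the hard Lefschetz theorem is in the spirit of \cite{EW}. For the group itself, traces of Frobenius on Hecke categories are studied in \cite{Et,Re}, and \cite{Re} also uses weights to pass to cells.

The plan is as follows. Section \ref{sec2} recalls the Hecke category, and Section \ref{sec3} constructs the cells of a spherical subgroup. Section \ref{sec4} shows that traces span the invariant functionals. Theorem \ref{main} is proved in Section \ref{sec5}, and its consequences in Section \ref{sec6}.

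\section{The Hecke category}\label{sec2}

We work with constructible $\Ql$-complexes on quotient stacks over $\overline{\mathbb F}_q$ and suppress Tate twists. For the six operations, weights and the decomposition theorem see \cite{BBD,LO,Su}. Since $F$ is a universal homeomorphism, $F^*=F^!$ is an equivalence compatible with these operations. A \emph{semisimple complex} is a finite sum of shifts of simple perverse sheaves. A simple perverse sheaf \emph{occurs in $K$ in degree $j$} if it is a constituent of $\pH^j(K)$.

Let $\CH=D^b_G(\fB\times\fB)$. For $A\in\CH$ and a complex $K$ on $\fB$, put
\[
A*K=p_{1!}(A\otimes p_2^*K).
\]
The same formula with an extra variable makes $\CH$ monoidal. On $\CH$ we shift the perverse $t$-structure and the Verdier duality $\DD$ so that the unit $\one$ is perverse and self-dual. Let $A^t$ be the transpose of $A$. Then $A^\vee=\DD A^t$ is both a left and a right dual of $A$. The letters $x,y,z$ will denote simple perverse sheaves in $\CH$.

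Convolution preserves equivariant semisimple complexes. Let $L$ be the class of an ample $G$-equivariant line bundle on $G/B$. Cup product with $L$ in the variable of integration is a natural map $L:A*K\to A*K[2]$. If $A$ and $K$ are semisimple perverse, the relative hard Lefschetz theorem gives
\begin{equation}\label{eq:HL}
L^j:\pH^{-j}(A*K)\xrightarrow{\ \sim\ }\pH^j(A*K).
\end{equation}

We call the value $a(x)$ of Lusztig's $a$-function the \emph{level} of $x$. It is invariant under transposition, $\DD$ and $F^*$. A semisimple complex has level $\ge i$ if all its constituents do. Let $\CC_a$ be the category of finite sums of the objects $x[a]$ with $a(x)=a$.

\begin{theorem}[\cite{L3,BFO,L6,LY}]\label{cells}
(i) If $z$ occurs in $x*y$ in degree $j$, then $a(z)\ge\max(a(x),a(y))$ and $|j|\le a(z)$.

(ii) For $A,A'\in\CC_a$, let $A\odot A'\in\CC_a$ be the part of $A*A'$ of level $a$ and degree $-a$. Then $(\CC_a,\odot)$ is a multifusion category, and the dual of $x[a]$ is $x^\vee[a]$. Its indecomposable summands are the $\CC_\cc$ for the two-sided cells of level $a$.
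\end{theorem}

The twisted case reduces to the untwisted one by \cite{LY}: up to convolution with an invertible object, each $x$ lies in the Hecke category of an endoscopic group.

Write the unit of $\CC_a$ as $e[a]$, with $e$ perverse. If $a(x)=a$, then $x$ occurs in $x*e$ in degree $a$. By \eqref{eq:HL} there are therefore maps
\begin{equation}\label{eq:split}
x[a]\longrightarrow x*e\xrightarrow{\ L^a\ }x*e[2a]\longrightarrow x[a]
\end{equation}
whose composite is the identity.

\section{Cells of a spherical subgroup}\label{sec3}

Until \S\ref{ss:end} we take $\nu=1$. In exchange, $H$ may be any connected affine group over $\Fq$ with a homomorphism to $G$ for which it has finitely many orbits on $G/B$. This includes $\widehat H$ and $\widehat B$.

Let $\CM=D^b_H(\fB)$. It has finitely many simple perverse sheaves, denoted by $m,m',n$. Define the \emph{level} $a(m)$ to be the largest $a(x)$ such that $m$ occurs in $x*m'$ for some $m'$. It is invariant under $F^*$. By Theorem \ref{cells} (i), every constituent of $x*m$ has level at least $\max(a(x),a(m))$.

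For semisimple complexes, let $\Hom_i(K,K')$ be the quotient of $\Hom(K,K')$ by the maps which factor through a semisimple complex of level $>i$. The adjunction between $x*-$ and $x^\vee*-$ passes to this quotient. If $m$ and $m'$ have level $\le i$, then $\Hom_i(m,m'[j])$ vanishes for $j<0$ and has dimension $\delta_{m,m'}$ for $j=0$.

\begin{lemma}\label{degree}
(i) If $m'$ occurs in $x*m$ in degree $j$, then $|j|\le a(m')$.

(ii) Each $m$ of level $a$ occurs in degree $a$ in $x*n$ for some $x$ and $n$ of level $a$.
\end{lemma}

\begin{proof}
(i) Fix $i$, and let $D$ be the largest degree in which a sheaf of level $\le i$ occurs in any $x*m$. By \eqref{eq:HL} the smallest such degree is $-D$. For $m,m'$ of level $\le i$ and any $j\ge D$, we get
\begin{equation}\label{eq:sym}
\begin{aligned}
[\pH^j(x*m):m']&=\dim\Hom_i(x*m,m'[-j])\\
&=\dim\Hom_i(m[j],x^\vee*m')=[\pH^{j}(x^\vee*m'):m].
\end{aligned}
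\end{equation}
Choose $x,m,m'$ such that this is nonzero for $j=D$. Then $m'$ occurs in $x*x^\vee*m'$ in degree $2D$. Only the constituents of $x*x^\vee$ of level $\le i$ can contribute, and they lie in degrees $\le i$. Hence $2D\le i+D$, that is, $D\le i$.

(ii) Choose $x$ of level $a$ and $m'$ such that $m$ occurs in $x*m'$. Convolving \eqref{eq:split} with $m'$ shows that $L^a$ is nonzero on the $m$-isotypic part of the perverse cohomology of $x*(e*m')$. This operator is natural in the second factor. So it is nonzero on the $m$-isotypic part of the perverse cohomology of $x*n$, for some constituent $n$ of $e*m'$. Thus $m$ occurs in $x*n$ in two degrees $j$ and $j+2a$, and (i) forces $j+2a=a$. Finally $a\le a(n)\le a(m)=a$.
\end{proof}

Let $\CM_a$ be the category of semisimple perverse sheaves of level $a$. For $A\in\CC_a$ and $m\in\CM_a$, the constituents of $A*m$ of level $a$ lie in degrees $\le0$. Let $A\odot m$ be their sum in degree $0$. Then
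\begin{equation}\label{eq:homa}
\Hom_a(A*m,m')=\Hom(A\odot m,m'),\qquad \Hom_a(A[j]*m,m')=0\quad(j>0)
\end{equation}
for $m'\in\CM_a$.

\begin{proposition}\label{module}
The operation $\odot$ makes $\CM_a$ a module category over $\CC_a$.
\end{proposition}

\begin{proof}
Both $(A\odot A')\odot m$ and $A\odot(A'\odot m)$ are canonically the part of $A*A'*m$ of level $a$ in the top degree $0$. This gives the associativity constraint, and the pentagon axiom is inherited from $*$. It remains to show that $e[a]\odot-$ is an equivalence.

Its matrix $(e_{mn})$ on simple objects is idempotent, has entries in $\mathbb Z_{\ge0}$, and is symmetric by \eqref{eq:sym}. The equation $e_{mm}=\sum_ne_{mn}^2$ shows that it is diagonal with entries $0$ and $1$. It fixes the class of every $x[a]\odot n$, so it is the identity by Lemma \ref{degree} (ii).
\end{proof}

The decomposition $\CC_a=\bigoplus\CC_\cc$ now gives $\CM_a=\bigoplus\CM_\cc$. Define $V_H$ on $\CC_a$ by \eqref{eq:V}, with $m$ running over $\mathrm{Irr}\,\CM_a$. Composition of morphisms identifies
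\[
V_H(A\odot A')=\bigoplus_{m,m'}\Hom(A\odot m',m)\otimes\Hom(A'\odot F^*m,m').
\]
The rule $\varphi_1\otimes\varphi_2\mapsto\varphi_2\otimes F^*\varphi_1$ identifies this space with $V_H(A'\odot F^*A)$, and makes $V_H$ an $F$-trace. Any $F$-trace on $\CC_a$ is a direct sum of $F$-traces on the $F$-stable summands $\CC_\cc$. So we may work with levels instead of two-sided cells.

\section{Lefschetz-Verdier traces and invariant functionals}\label{sec4}

Let $\gamma:\fB\to\fB\times\fB$ be the map $b\mapsto(Fb,b)$. For $A\in\CH$ put
\[
\ch A=R\Gamma(\fB,\gamma^*A),
\]
a graded representation of $G^F$. For simple $x$, it is either zero or the intersection cohomology of the closure of a Deligne-Lusztig variety, with coefficients attached to a character of some $T^{wF}$. By \cite[Corollary 7.7]{DL} and d\'evissage, every irreducible representation occurs in some $\ch x$. This is the only use of the divisibility condition on $r$. For any $r$ prime to $q$, what follows holds for the representations which do occur.

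The map $(g,b)\mapsto(gFb,gb)$ from $G\times\fB$ to $\fB\times\fB$ is smooth, because $dF=0$. Hence $\gamma^*x$ is a pure perverse sheaf, and $\ch x$ is pure. Verdier duality and hard Lefschetz give isomorphisms of $G^F$-modules
\begin{equation}\label{eq:dual}
H^j(\ch x)^*\cong H^{-j}(\ch\DD x)\cong H^j(\ch\DD x).
\end{equation}

The complex $\ch(A*A')$ is the cohomology of $\fB\times\fB$ with coefficients in $A(Fb,b')\otimes A'(b',b)$. The substitution $(b,b')=(c',Fc)$ gives a $G^F$-isomorphism
\[
c_{A,A'}:\ch(A*A')\xrightarrow{\ \sim\ }\ch(A'*F^*A).
\]
Rotating two factors in succession is the same as rotating their product, and $c_{\one,A}$ is the identity.

Let $K,K'\in\CM$. By adjunction, a morphism $\varphi:A*K'\to K$ gives a morphism $A\to K\boxtimes\DD K'$. If $K'=F^*K$, restrict it along $\gamma$ and evaluate, to get
\[
\gamma^*A\longrightarrow F^*K\otimes\DD F^*K\longrightarrow\omega_\fB .
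\]
Integration over $\fB$ yields the Lefschetz-Verdier trace
\[
\tau(\varphi)\in\Hom_{H^F}(H^0(\ch A),\Ql).
\]
It is natural in $A$, and a shift of $K$ changes it only by a sign.

The trace has the usual cyclic property (cf.\ \cite{LZ}). For $\varphi_1:A*K'\to K$ and $\varphi_2:A'*F^*K\to K'$,
\begin{equation}\label{eq:cyc}
\tau\bigl(\varphi_1\circ(A*\varphi_2)\bigr)=\tau\bigl(\varphi_2\circ(A'*F^*\varphi_1)\bigr)\circ c_{A,A'} .
\end{equation}
Indeed, both sides are the integral of the morphism
\[
A(Fb,b')\otimes A'(b',b)\to K(Fb)\otimes\DD K'(b')\otimes K'(b')\otimes\DD F^*K(b)\to\omega_{\fB\times\fB}.
\]
Taking $A=\one$ in \eqref{eq:cyc}, we find for $\psi:A*F^*K\to K'$ and $g:K'\to K$ that
\begin{equation}\label{eq:dinat}
\tau(g\circ\psi)=\tau(\psi\circ(A*F^*g)).
\end{equation}
In particular, the trace on a direct sum is the sum of the traces of the diagonal blocks.

We now rewrite $\tau$ on the stack $\fX=H\backslash\fB$. We use its self-dual perverse $t$-structure, which differs from that of $\fB$ by a harmless shift. Since $\fX$ has finitely many points, the simple perverse sheaves on $\fX\times\fX$ are the $m'\boxtimes\DD m$. Let $\Delta$ be the diagonal of $\fX$, and put
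\[
\kappa:H\backslash(\fB\times\fB)\to\fX\times\fX,\quad (b,b')\mapsto(b,Fb'),\qquad
Q_A=\kappa_!A,\qquad\Omega=\Delta_*\omega_\fX .
\]
Both $Q_A$ and $\Omega$ are bounded. Adjunction gives
\begin{equation}\label{eq:adj}
\Hom(A*F^*K,K')=\Hom(Q_A,K'\boxtimes\DD K),\qquad
\Hom(K'\boxtimes\DD K,\Omega)=\Hom(K',K).
\end{equation}
Write $\widetilde\varphi$ for the image of $\varphi$ under the first identification. Let $\mathrm{ev}_K:K\boxtimes\DD K\to\Omega$ correspond to $\mathrm{id}_K$ under the second.

The fibre product of $\kappa$ and $\Delta$ is the stack of pairs $(b',h)\in\fB\times H$, modulo the action $g(b',h)=(gb',ghF(g)^{-1})$ of $H$. By Lang's theorem it is $H^F\backslash\fB$, mapped in by $\gamma$. Base change therefore gives
\begin{equation}\label{eq:lang}
\Hom(Q_A,\Omega)=\Hom_{H^F}(H^0(\ch A),\Ql).
\end{equation}
Under this identification, $\mathrm{ev}_K\circ\widetilde\varphi$ is obtained by restricting $\varphi$ along $\gamma$, evaluating and integrating. So it equals $\tau(\varphi)$, up to a fixed nonzero constant which comes from trivializing the dualizing complexes.

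\begin{proposition}\label{span}
If $A$ is semisimple, then $\Hom_{H^F}(H^0(\ch A),\Ql)$ is spanned by the traces of the morphisms $A*F^*m\to m$ with $m$ simple.
\end{proposition}

\begin{proof}
Pass to a finite field over which $A$ has a Weil structure, pure of weight $0$. Then $Q_A$ has weights $\le0$ and $\Omega$ has weights $\ge0$.

Every mixed complex lies in a triangle between a complex of weights $\le0$ and one of weights $\ge1$. This is clear for shifts of pure perverse sheaves. It passes to extensions by the $3\times3$ lemma, since there are no nonzero morphisms over the finite field from weights $\le0$ to weights $\ge2$ (\cite[5.1.15]{BBD}). So we have a triangle
\[
P\to\Omega\to R\to P[1],
\]
with $P$ of weights $\le0$ and $R$ of weights $\ge1$. As $\Omega$ and $R[-1]$ have weights $\ge0$, the complex $P$ is pure.

Now take morphisms over $\overline{\mathbb F}_q$. The space $\Hom(Q_A,R)$ has weights $\ge1$. The space $\Hom(Q_A,\Omega)$ is pure of weight $0$, by \eqref{eq:lang} and the purity of $\ch A$. Hence the map from the latter to the former is zero, and every morphism $Q_A\to\Omega$ factors through $P$.

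Over $\overline{\mathbb F}_q$, the complex $P$ is a sum of objects $m'[j]\boxtimes\DD m$. By \eqref{eq:adj}, a map from such an object to $\Omega$ factors through $\mathrm{ev}_m$. Thus every morphism $Q_A\to\Omega$ is a sum of morphisms $\mathrm{ev}_m\circ\widetilde\varphi$.
\end{proof}

We will apply the theory several times to the diagonal subgroup of $G\times G$. There $\CM$ is $\CH$ itself, and
\[
(A\boxtimes A')*z=A*z*A'^t,\qquad\ch(A\boxtimes A')=\ch A\otimes\ch A' .
\]

\begin{corollary}\label{full}
For semisimple $A,A'\in\CH$, every $G^F$-map $\ch A\to\ch A'$ of degree $0$ is a sum of composites
\[
\ch A\longrightarrow\ch(z*z^\vee*A)\xrightarrow{\ c\ }\ch(z^\vee*A*F^*z)\xrightarrow{\ \ch g\ }\ch A',
\]
where the first arrow comes from $\one\to z*z^\vee$ and $g$ is a morphism in $\CH$.
\end{corollary}

\begin{proof}
Let $\mathcal U$ be the span of these composites. By Proposition \ref{span}, the invariant pairings of degree $0$ between $\ch A$ and $\ch\DD A'$ are spanned by the traces of morphisms $\varphi:A*F^*z*A'^\vee\to z$.

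Let $\varphi_2:z^\vee*A*F^*z*A'^\vee\to\one$ and $g:z^\vee*A*F^*z\to A'$ be adjoint to $\varphi$. Apply \eqref{eq:cyc} to $\varphi_2$ and to the identity $\varphi_1:(z\boxtimes\one)*\one\to z$. We obtain
\[
\tau(\varphi)=\tau(\mathrm{ev})\circ(u\otimes\mathrm{id}),
\]
where $\mathrm{ev}:A'*A'^\vee\to\one$ is the evaluation and $u\in\mathcal U$ is the composite attached to $z$ and $g$. So $\dim\mathcal U$ is at least the dimension of the space of invariant pairings. By \eqref{eq:dual}, the latter equals the dimension of the space of all $G^F$-maps $\ch A\to\ch A'$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

\subsection{Reduction to a single level}

Define the \emph{level} $a(\pi)$ of an irreducible representation of $G^F$ to be the largest $a(x)$ such that $\pi$ occurs in $\ch x$. By \eqref{eq:dual}, $a(\pi^*)=a(\pi)$. For a semisimple complex $A\in\CH$, let $W^i(A)$ be the span of the traces of all $\varphi:A*F^*K\to K$ with $K$ semisimple of level $\ge i$.

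\begin{lemma}\label{filtration}
The space $W^i(A)$ consists of the $H^F$-invariant functionals on $H^0(\ch A)$ which vanish on all irreducible subrepresentations of level $<i$.
\end{lemma}

\begin{proof}
Let $\varphi:A*F^*m\to m$ with $a(m)\ge i$. Then $m$ is a summand of $y*K'$, where $a(y)\ge i$ and $K'$ is a shifted simple object. The composite $A*F^*m\to m\to y*K'$ factors by adjunction through the unit map $A*F^*m\to y*y^\vee*A*F^*m$. Hence so does $\varphi$. By naturality, $\tau(\varphi)$ factors through $\ch(y*y^\vee*A)$, whose constituents have level $\ge i$. This proves one inclusion.

For the other, suppose first that $A$ has level $\ge i$. By \eqref{eq:dinat}, a morphism $\varphi:A*F^*m\to m$ has the same trace as $A*F^*\varphi$, which is attached to the object $K=A*F^*m$ of level $\ge i$. By Proposition \ref{span}, $W^i(A)$ then contains all invariant functionals.

In general, an invariant functional vanishing in levels $<i$ is a sum of composites $\ch A\to\ch A'\to\Ql$, where $A'$ has level $\ge i$, the first map is $G^F$-equivariant and the second is $H^F$-invariant. By Corollary \ref{full} it suffices to show that the spaces $W^i$ are stable under pull-back by the maps $\ch g$ and $c_{z,A''}$. The first is naturality. For the second, let $\varphi:A''*F^*z*F^*K\to K$. Apply \eqref{eq:cyc} with $\varphi_1=\mathrm{id}_{z*K}$ and $\varphi_2=\varphi$. It gives $\tau(\varphi)\circ c_{z,A''}=\tau(z*\varphi)$, and $z*K$ has level $\ge i$ if $K$ does.
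\end{proof}

If $\varphi:A*F^*m\to m$ factors through a semisimple complex of level $>a$, then $\tau(\varphi)\in W^{a+1}(A)$ by \eqref{eq:dinat}. Write $(\,\cdot\,)_a$ for the part of level $a$ of a representation. Lemma \ref{filtration} gives, for every semisimple $A$, a surjection
\begin{equation}\label{eq:surj}
\bigoplus_{a(m)=a}\Hom_a(A*F^*m,m)\longrightarrow W^a(A)/W^{a+1}(A)=\Hom_{H^F}(H^0(\ch A)_a,\Ql).
\end{equation}

\subsection{Vanishing result}

The next lemma is due to Lusztig \cite{L1,L6}. We include a proof, which is short at this point.

\begin{lemma}\label{vanish}
For $A\in\CC_a$ one has $H^j(\ch A)_a=0$ for $j>0$. Every $\pi$ of level $a$ occurs in $H^0(\ch A)$ for some $A\in\CC_a$.
\end{lemma}

\begin{proof}
Suppose that $\pi$ has level $a$ and occurs in $H^j(\ch x[a])$, where $a(x)=a$. By \eqref{eq:dual}, $\pi\boxtimes\pi^*$ occurs in $H^{2j}(\ch(x[a]\boxtimes(\DD x)[a]))$. It has level $2a$ and a nonzero functional invariant under the diagonal. Now \eqref{eq:surj} and \eqref{eq:homa}, applied to $G\times G$, give $j\le0$.

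For the second statement, choose $x$ of level $a$ such that $\pi$ occurs in $\ch x$. By \eqref{eq:split}, $L^a$ is nonzero on the $\pi$-isotypic part of $\ch(x*e)$. The isomorphism $c_{x,e}$ carries $L$ to cup product with $F^*L$ on $R\Gamma(\fB,\gamma^*(e*F^*x))$, and this operator is natural in the kernel. So its $a$-th power is nonzero on the $\pi$-isotypic part of $\ch y$, for some constituent $y$ of $e*F^*x$. Necessarily $a(y)=a$. Thus $\pi$ occurs in $\ch y$ in degrees $j$ and $j+2a$. By the first statement and \eqref{eq:dual}, both lie in $[-a,a]$. Hence $j+2a=a$, and we may take $A=y[a]$.
\end{proof}

For $A\in\CC_a$ and $\pi$ of level $a$, put
\[
\uch A=H^0(\ch A)_a,\qquad Z_\pi(A)=\Hom_{G^F}(\uch A,\pi).
\]
By Lemma \ref{vanish} we have $H^0(\ch(A*A'))_a=\uch(A\odot A')$ canonically. So the maps $c_{A,A'}$ make $Z_\pi$ an $F$-trace, and it is nonzero. Combining \eqref{eq:homa} and \eqref{eq:surj}, we obtain a surjection
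\begin{equation}\label{eq:map}
\underline\tau:V_H(A)\longrightarrow\Hom_{H^F}(\uch A,\Ql)=\bigoplus_{a(\pi)=a}Z_\pi(A)\otimes\Hom_{H^F}(\pi,\Ql).
\end{equation}
It is a morphism of $F$-traces by \eqref{eq:cyc}.

\subsection{Non-vanishing result}

\begin{proposition}\label{inj}
The map \eqref{eq:map} is injective.
\end{proposition}

\begin{proof}
Let $A\in\CC_a$, and represent an element of the kernel by morphisms $\varphi_m:A*F^*m\to m$ with $a(m)=a$. The sum of their traces lies in $W^{a+1}(A)$. After adding suitable $\varphi_m$ with $a(m)>a$, we therefore have
\[
\sum_m\mathrm{ev}_m\circ\widetilde\varphi_m=0\quad\text{in }\Hom(Q_A,\Omega).
\]
By \eqref{eq:adj}, no $(m'\boxtimes\DD m)[j]$ with $j>0$ maps nontrivially to $\Omega$. So $\Omega$ lies in perverse degrees $\ge0$. The maps $\mathrm{ev}_m$ are nonzero and their sources are distinct simple objects, so they embed $\bigoplus_m m\boxtimes\DD m$ in $\pH^0(\Omega)$. It follows that $\pH^0(\widetilde\varphi_m)=0$ for every $m$. Equivalently,
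\begin{equation}\label{eq:zero}
\widetilde\varphi_m\text{ vanishes on }{}^p\tau_{\le0}Q_A .
\end{equation}

For a complex $Q$ on $\fX\times\fX$, write $Q\circ n=\mathrm{pr}_{1!}(Q\otimes\mathrm{pr}_2^*n)$. This complex is bounded above, and
\[
Q_A\circ n=A*F^*n,\qquad(m'\boxtimes\DD m)\circ n=m'\otimes R\!\Hom(n,m)^* .
\]
The second formula shows that $-\circ n$ is right $t$-exact. Call $Q$ \emph{negligible} if all its constituents $m'\boxtimes\DD m$ have $a(m')>a$. In that case all constituents of $Q\circ n$ have level $>a$.

We claim that ${}^p\tau_{>0}Q_A$ is negligible. If $Q_A$ is not itself negligible, let $j$ be the largest degree in which $\pH^j(Q_A)$ is not. Choose a subobject $Q\subset\pH^j(Q_A)$ with negligible cokernel, which has a simple quotient $m'\boxtimes\DD n$ with $a(m')\le a$. Modulo constituents of level $>a$, right exactness gives
\[
\pH^j(A*F^*n)\cong\pH^0(\pH^j(Q_A)\circ n)\cong\pH^0(Q\circ n),
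\]
and the last sheaf maps onto $m'$. So $m'$ occurs in $A*F^*n$ in degree $j$. By Lemma \ref{degree} (i), $j\le a(m')-a\le0$. This proves the claim.

Now let $a(m)=a$. By the claim, the map
\[
\pH^0\bigl(({}^p\tau_{\le0}Q_A)\circ m\bigr)\longrightarrow\pH^0(A*F^*m)
\]
has cokernel of level $>a$, so its image contains $A\odot F^*m$. The morphism $\varphi_m$ is the composite of $\widetilde\varphi_m\circ m$ with the counit $(m\boxtimes\DD m)\circ m\to m$. By \eqref{eq:zero} it vanishes on this image. Hence $\varphi_m$ represents zero in $\Hom(A\odot F^*m,m)$.
\end{proof}

\subsection{End of the proof}\label{ss:end}

We have proved Theorem \ref{main} (ii) for $\nu=1$. For a general datum, apply this to $\widehat H$. The category $\CM$ is the direct sum of its parts on which $S$ acts by the various characters $\chi$, and these are stable under $\CH$ and $F^*$. Likewise
\[
\Hom_{\widehat H^F}(\pi,\Ql)=\bigoplus_\chi\Hom_{H^F}(\pi,\chi\circ\partial).
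\]
Let $m$ belong to $\chi$, and let $h\in H^F$ have lift $\hat h$. The equivariant structure gives an isomorphism $\theta_{\hat h}:h^*m\cong m$. The corresponding isomorphism for $F^*m$ is $F^*\theta_{F\hat h}$, which differs from $F^*\theta_{\hat h}$ by the scalar by which $\partial(h)$ acts on $m$. A morphism $\varphi:A*F^*m\to m$ commutes with these isomorphisms. Hence $\tau(\varphi)$ is an eigenvector of $H^F$ with character $(\chi\circ\partial)^{\pm1}$. The sign depends only on the convention for central characters, which we fix so that it is $+$. So the isomorphism \eqref{eq:map} respects the two decompositions, and (ii) follows.

We turn to (i). For $A'\in\CC_a$ consider the $F$-trace
\[
I_{A'}(A)=\bigoplus_{z\in\mathrm{Irr}\,\CC_a}\Hom(A\odot F^*z,\,z\odot A').
\]
It is the free $F$-trace on $A'$, in the sense that
\begin{equation}\label{eq:free}
\Hom(I_{A'},Z)=Z(A')
\end{equation}
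for every $F$-trace $Z$. This is the Yoneda lemma for the tube category of $\CC_a$: a morphism $A\odot F^*z\to z\odot A'$ acts on $Z$ by the composite in Corollary \ref{full}, formed with $\odot$.

Apply (ii) to the diagonal in $G\times G$. A simple object $z$ of $\CH$ has level $2a(z)$ in this module category, and $A\boxtimes A''$ acts on $\CM_{2a}$ by $A\odot-\odot A''^t$ for $A,A''\in\CC_a$. Fix the second variable so that $A''^t$ is dual to $A'$. The left side of (ii) becomes $I_{A'}$. By \eqref{eq:dual} we have $\dim Z_{\pi^*}(A'')=\dim Z_\pi(A')$, and so
\[
I_{A'}\cong\bigoplus_{a(\pi)=a}Z_\pi^{\oplus\dim Z_\pi(A')}.
\]
Take for $A'$ the sum of all simple objects, so that every $Z_\pi(A')$ is nonzero. Then \eqref{eq:free} gives
\[
\dim Z_{\pi'}(A')=\sum_\pi\dim Z_\pi(A')\,\dim\Hom(Z_\pi,Z_{\pi'}).
\]
Hence $\dim\Hom(Z_\pi,Z_{\pi'})=\delta_{\pi,\pi'}$. By \eqref{eq:free}, $I_{A'}$ is a projective generator of the category of $F$-traces. So this category is semisimple, and the $Z_\pi$ are its distinct simple objects.

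Each $Z_\pi$ is supported on one $F$-stable cell $\cc$. It is the cell of largest level whose Deligne-Lusztig varieties contain $\pi$ in their intersection cohomology. This is the condition which defines Lusztig's family $\CE_\cc$ (\cite[Chapter 6]{L1}, \cite{L5,L6}). The proof of Theorem \ref{main} is complete. \qed

\section{Lusztig's groups and the classical case}\label{sec6}

\begin{lemma}\label{inner}
In cases (a), (b) and (c), $\CC_\cc$ is equivalent to the convolution category $\Coh_\Gamma(Y\times Y)$ for a finite $\Gamma$-set $Y$. Moreover there is an invertible object $u\in\CC_\cc$ with isomorphisms $u\odot F^*A\cong A\odot u$, natural and multiplicative in $A$.
\end{lemma}

\begin{proof}
For unipotent cells the first statement is the theorem of Bezrukavnikov, Finkelberg and Ostrik \cite{BFO}. In case (c) the centre of $G$ is connected. By \cite{LY}, $\CC_\cc$ is then a matrix category over the category of a unipotent cell of an endoscopic group of classical type, so it has the same form.

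In case (a), Frobenius acts by powers of $q^{1/2}$ on the multiplicity spaces of convolution (see \cite{BY,L5}). After a Tate twist, $F^*$ is isomorphic to the identity monoidal functor, and we take $u$ to be the unit.

In cases (b) and (c), $\Gamma$ is an elementary abelian $2$-group and $|\CE_\cc|=|\Gamma|^2$ by \cite[Theorem 4.23]{L1}. For $\SO_{2n+1}$ we use here that $F$ does not exchange the two symplectic factors of a semisimple centralizer in $\mathrm{Sp}_{2n}$. The centre $\CZ$ of $\CC_\cc$ has $|\Gamma|^2$ simple objects, all invertible.

Let $\CZ_F$ be the category of objects $u$ equipped with multiplicative isomorphisms $u\odot F^*A\cong A\odot u$. Since $\CC_\cc$ is pivotal, $u\mapsto\Hom(-,u)$ identifies $\CZ_F$ with the category of $F$-traces. So it too has $|\Gamma|^2$ simple objects, by Theorem \ref{main} (i). For simple $u,u'\in\CZ_F$, the object $u'\odot u^\vee$ of $\CZ$ is nonzero, and
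\[
\Hom_\CZ(z,u'\odot u^\vee)=\Hom_{\CZ_F}(z\odot u,u').
\]
Hence the group $\mathrm{Irr}\,\CZ$ acts transitively on $\mathrm{Irr}\,\CZ_F$, and by counting it acts freely. Taking $u'=u$ shows that $u\odot u^\vee$ is the unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gamma}]
The functor $f=u\odot F^*(-)$ is an autoequivalence of the module category $\CM_\cc$. Replacing $Z$ by $Z(-\odot u)$ identifies $F$-traces with traces for the identity functor. It takes $V_{H,\nu}$ to $A\mapsto\bigoplus_m\Hom(A\odot fm,m)$.

Put $Y'=Y\sqcup\Gamma$. Both $\CC_\cc$ and the category $\Coh_\Gamma(\Gamma\times\Gamma)$ of $\Gamma$-graded vector spaces are corners of the indecomposable multifusion category $\Coh_\Gamma(Y'\times Y')$. Restriction to a corner is an equivalence on module categories and on traces (Morita invariance, cf.\ \cite[Chapter 7]{EGNO}). It commutes with the formation of \eqref{eq:V}, because an object of a corner kills the simple objects outside the corresponding part of the module category.

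So we may replace $\CC_\cc$ by $\Gamma$-graded vector spaces, and $\CM_\cc$ by a semisimple category $\CN$ with an action of $\Gamma$ and an equivariant autoequivalence $f$. A trace is now a vector bundle on $\Gamma$, equivariant under conjugation. The simple ones are indexed by the pairs $(x,\sigma)$, and this defines $\pi_{x,\sigma}$.

Put $\Xi=\mathrm{Irr}\,\CN$. Its $\Gamma$-orbits correspond to the indecomposable summands of $\CM_\cc$. The fibre of $V_{H,\nu}$ at $x$ is
\[
\bigoplus_{\xi\in\Xi^{xf}}\Hom(xf\xi,\xi).
\]
This is a sum of lines permuted by $Z_\Gamma(x)$. Let $\varepsilon_{x,\xi}$ be the character of $Z_\Gamma(x)_\xi$ on the line indexed by $\xi$. The formula follows from Theorem \ref{main} (ii) and Frobenius reciprocity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classical}]
(i) A $\Gamma$-orbit in $\Xi$ contributes only if it is $f$-stable. Consider such an orbit, with base point $\xi$ and stabilizer $\Gamma_0$. The elements $x$ with $xf\xi=\xi$ form a coset of $\Gamma_0$. For each of them the orbit contributes $\mathrm{Ind}_{\Gamma_0}^\Gamma\varepsilon_{x,\xi}$, which is multiplicity free.

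For $y\in\Gamma_0$, let $\beta(y,\cdot)$ be the character of $\Gamma_0$ on the line $\Hom(y\xi,\xi)$. Then $\beta$ is the commutator pairing of the central extension of $\Gamma_0$ defined by $\xi$, so it is bimultiplicative and alternating. Composition of morphisms gives $\varepsilon_{yx,\xi}=\beta(y,\cdot)\,\varepsilon_{x,\xi}$. Hence the contribution of the orbit is the characteristic function of a coset of
\[
\{(y,\sigma)\in\Gamma_0\times\widehat\Gamma:\ \sigma|_{\Gamma_0}=\beta(y,\cdot)\}.
\]
This subgroup has order $|\Gamma|=2^d$, and it is isotropic for the form $((y,\sigma),(y',\sigma'))\mapsto\sigma(y')\sigma'(y)$.

(ii) Keep $r$ fixed and replace $F$ by $F^n$. This replaces $f$ by $f^n$. A finite semisimple category with a $\Gamma$-action has only finitely many equivariant autoequivalences up to isomorphism. Choose $n$ such that $f^n$ is isomorphic to the identity, both for $(H,\nu)$ and for the group $\widehat B$ in place of $H$.

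Let $\pi'$ be the representation of $G^{F^n}$ labelled by $(1,\mathrm{triv})$. It is unipotent if $\cc$ is. The fibre of $V$ at $x=1$ is now the permutation representation on $\Xi$. So $m(\pi',\nu_n)$ is the number of all cells of $(H,\nu)$ over $\cc$, which is at least $N$.

For $\widehat B$, the category $\CM$ is $\CH$ itself, which has at least one cell over $\cc$. The same computation shows that $\pi'$ has a nonzero functional invariant under $\widehat B^{F^n}$, hence under $U^{F^n}$. So $\pi'$ lies in the principal series, and (i) completes the proof.
\end{proof}

\end{document}
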